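\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bo}{{\mathbf o}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PAut}{\operatorname{PAut}}
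\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[Automorphisms of Enveloping Algebras]{Automorphisms of Semisimple Enveloping Algebras and Their Classical Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every complex semisimple Lie algebra $\fg$, we prove that the automorphism group of the enveloping algebra $U(\fg)$ is isomorphic to the group of Poisson automorphisms of $S(\fg)$. This is the semisimple counterpart of the conjecture of Belov-Kanel and Kontsevich on Weyl algebras. We describe both groups through the Poisson automorphisms of the nilpotent cone. We also show that every isomorphism between minimal primitive quotients of $U(\fg)$ lifts to $U(\fg)$, and that every Poisson isomorphism between closures of regular coadjoint orbits extends to $\fg^*$.
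\end{abstract}

\maketitle

\section{Introduction}
An automorphism of a filtered algebra need not respect the filtration, and so it has no evident classical limit. We show that the enveloping algebra of a semisimple Lie algebra nevertheless has the same automorphism group as its associated graded Poisson algebra.

\subsection{Quantum and Classical Automorphisms}
Let $\fg$ be a complex semisimple Lie algebra with Cartan subalgebra $\fh$ and Weyl group $W$, and put $\fc=\fh^*/W$. The isomorphisms of Harish-Chandra and Chevalley identify $\C[\fc]$ with the center of $U(\fg)$ and with the Poisson center of $S(\fg)$. We write $\PAut$ for groups of Poisson automorphisms. Our main result is:

\begin{thm}\label{thm 1}
There is an isomorphism of groups
\[
\Aut U(\fg)\cong \PAut S(\fg)
\]
that is the identity on $\Aut(\fg)$ and is compatible with the two actions on $\fc$.
\end{thm}

The proof also gives the structure of these groups. For $\lambda\in\fh^*$, let $U_\lambda$ and $S_\lambda$ be the fibers of $U(\fg)$ and $S(\fg)$ over the image of $\lambda$ in $\fc$. The algebras $U_\lambda$ are the minimal primitive quotients of $U(\fg)$, and the varieties $\cN_\lambda=\Spec S_\lambda$ are the closures of the regular coadjoint orbits. In particular $\cN_0$ is the nilpotent cone. Put $\Gamma=\PAut S_0$.

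\begin{thm}\label{thm 2}
There are homomorphisms $Q:\Gamma\to\Aut U(\fg)$ and $P:\Gamma\to\PAut S(\fg)$ with the following properties.
\begin{enumerate}
\item Every algebra isomorphism $U_\mu\to U_\lambda$ is induced by $Q(\phi)$ for exactly one $\phi\in\Gamma$.
\item Every Poisson isomorphism $S_\mu\to S_\lambda$ is induced by $P(\phi)$ for exactly one $\phi\in\Gamma$. Moreover, $P(\phi)$ induces $\phi$ on $S_0$.
\item $Q(\phi)$ and $P(\phi)$ act on $\fc$ by the same diagram automorphism.
\end{enumerate}
\end{thm}

Let $\Gamma^\circ$ be the kernel of the homomorphism $\Gamma\to\Out(\fg)$ given by (3). Let $\Gamma^\circ(\C[\fc])$ be the group of $\C[\fc]$-linear Poisson automorphisms of $S_0\otimes\C[\fc]$ that lie in $\Gamma^\circ$ at the geometric generic point of $\fc$. We will identify both groups in Theorem \ref{thm 1} with
\begin{equation}\label{structure}
\Gamma^\circ(\C[\fc])\rtimes\Out(\fg).
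\end{equation}

\subsection{Weyl Algebras and the Rank One Case}
Starting from a question in deformation quantization \cite[Section~4.1]{Kn}, Belov-Kanel and Kontsevich conjectured that the automorphism group of a Weyl algebra is isomorphic to the group of polynomial symplectomorphisms of affine space \cite{BKK}. They proved this for the tame subgroups. The full conjecture is the subject of the preprint \cite{KEY}, and its version for Morita autoequivalences is the subject of \cite{Do}. We use neither of these.

For enveloping algebras, the earlier comparisons we know of concern the quotients $U_\lambda$ for $\mathfrak{sl}_2$. Dixmier found generators for their automorphism groups \cite{Di}. Naurazbekova and Umirbaev \cite{NU} compared these groups with the Poisson ones. Castellan \cite{Ca} made the comparison for Kleinian singularities of types $A$ and $D$, and proposed that it should hold for all conical symplectic singularities. Theorem \ref{thm 2} contains the case of nilpotent cones.

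These works rely on explicit descriptions of the groups. Such descriptions are not to be expected for $U(\fg)$ itself, since $U(\mathfrak{sl}_2)$ already has wild automorphisms \cite{J}. In arbitrary rank, Alev and Polo \cite{AP} and Tikaradze \cite{Ti} obtained strong restrictions on finite groups of automorphisms, the latter by reduction modulo $p$.

\subsection{Methods}
We pass from the quantum side to the classical side as in \cite{BKK,Ts,Ti}. In characteristic $p$, the algebra $U_\lambda$ is finite over its center. By \cite{BMR}, that center is a Frobenius twist of $S_{\wp(\lambda)}$, where $\wp(\lambda)=\lambda-\lambda^{1/p}$. An isomorphism of algebras therefore restricts to an isomorphism of centers. Two difficulties remain.

The first is to reverse this restriction. A Poisson isomorphism defines a new degree function on the center, which we extend to $U_\lambda$. The resulting associated graded algebra is a subalgebra of $S_0$, and we must show that it is all of $S_0$. For this we degenerate the projective closure of the orbit. The special fiber will be seminormal, one of its components will realize the new degree function, and the Poisson bracket will vanish along every component. Elements of $U_\lambda$ then have symbols on all the components. Seminormality makes these symbols glue, and a dimension count shows that every section on the special fiber is a symbol. The degeneration comes from the minimal model program. The vanishing of the bracket is proved by a maximum principle, which combines Demailly's approximation method \cite{De} with a variant of the second order estimate of Aubin and Yau \cite{Au,Y}.

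The second difficulty is that restriction to the center changes the parameter from $\lambda$ to $\wp(\lambda)$, so it does not relate the two families over $\fc$. We turn this to our advantage. Since $\wp$ is invariant under integral translations, an isomorphism at one parameter propagates to a Zariski dense set of parameters, and from there to all of them. Both families of automorphism groups thereby become constant, and it suffices to compare them at $\lambda=0$.

Section \ref{reduction} sets up the reduction modulo $p$. Section \ref{degenerations} constructs the degeneration, and Section \ref{lifting} uses it to lift Poisson isomorphisms. Section \ref{main section} proves Theorems \ref{thm 1} and \ref{thm 2}.

\subsection{Future Directions}
The map $P$ and the image of $Q$ are canonical. The isomorphism of Theorem \ref{thm 1}, however, uses an identification of $\C$ with an ultraproduct of fields of positive characteristic, and we do not prove that it is independent of this choice. It would also be interesting to know whether Theorem \ref{thm 1} holds for all finite-dimensional Lie algebras.

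\subsection{Notation and Conventions}
We fix a Chevalley basis $\{\xi_i\}$ of $\fg$, and regard $\Out(\fg)$ as the group of pinned automorphisms. Coordinates on $\fh^*$ are taken in the basis of fundamental weights. The Harish-Chandra isomorphism is normalized so that $U_\lambda$ depends only on $W\lambda$. We write $N$ for the number of positive roots, $n=2N$, and $F_j$ for the standard filtrations. All primes $p$ are large with respect to $\fg$.

\section{Central Quotients and Reduction Modulo $p$}\label{reduction}
In this section we place all the algebras $U_\lambda$ in one skew field, and we define the classical limit of an isomorphism between two of them.

\subsection{The Big Cell}
Let $k$ be algebraically closed, of characteristic $0$ or $p$. Let $A=k\langle x_1,\dots,x_N,\partial_1,\dots,\partial_N\rangle$ be the Weyl algebra of the big cell in the flag variety, filtered by order, and let $\bD=\Frac A$. We filter $k[x,y]$ by the degree in $y$ and set $\{y_i,x_j\}=\delta_{ij}$. The action of $\fg$ on the basic affine space gives polynomials $v_\xi(x,y)$, linear in $y$, and $\fh$-valued polynomials $m_\xi(x)$, such that
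\[
\xi\mapsto v_\xi(x,\partial)+\langle\lambda-\rho,m_\xi(x)\rangle,\qquad
\xi\mapsto v_\xi(x,y)+\langle a,m_\xi(x)\rangle
\]
define homomorphisms $U_\lambda\to A$ and $S_a\to k[x,y]$. The following is standard: see \cite{Ks,Co}, and \cite[Section~3]{BMR} in characteristic $p$.

\begin{fact}\label{basic facts}
The algebras $U(\fg)$ and $S(\fg)$ are free over $k[\fc]$, each $S_a$ is a normal domain, and $\gr U_\lambda=\gr S_a=S_0$. The two maps above are injective and strictly compatible with the filtrations. They identify $\Frac U_\lambda$ with $\bD$ and $\Frac S_a$ with $k(x,y)$.
\end{fact}

A nonzero element $u$ of $\Frac U_\lambda$ or $\Frac S_a$ thus has a principal symbol $\sigma(u)$, which is a homogeneous element of $\Frac S_0$.

\subsection{Frames}
\begin{defn}
A {\em frame} of $U_\lambda$ is a Lie homomorphism $f:\fg\to U_\lambda$ that induces an isomorphism $U_\mu\to U_\lambda$ for some $\mu$. We denote this isomorphism by $f$ as well. The {\em degree} of $f$ is the least $j$ with $f(\fg)\subset F_jU_\lambda$. For nonzero $u\in\bD$ we put
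\[
\sigma_f(u)=\sigma(f^{-1}u),\qquad \deg_f(u)=\deg\sigma_f(u).
\]
Frames $f$ of $U_\lambda$ and $f'$ of $U_{\lambda'}$ are {\em parallel} if $\sigma_f=\sigma_{f'}$ on $\bD$. We define {\em Poisson frames} of $S_a$ and their parallelism in the same way, using $k(x,y)$.
\end{defn}

\begin{lemma}\label{parallel}
Two frames, or two Poisson frames, $f$ and $f'$ are parallel if and only if $\deg_f(f'(\xi)-f(\xi))\leq0$ for all $\xi\in\fg$. Parallel frames with the same parameter are equal.
\end{lemma}
\begin{proof}
The condition says that $\sigma_f(f'(\xi))=\xi$, so it is necessary. If it holds, then $\sigma_f(f'(u))=\sigma(u)$ for every $u$ in the source of $f'$, which gives $\sigma_f=\sigma_{f'}$. If the parameters agree, then $f'(\xi)-f(\xi)$ is a scalar. It vanishes because $\fg=[\fg,\fg]$.
\end{proof}

\subsection{Centers and Norms}
Suppose that $k$ has characteristic $p$. We identify the center of $A$ with $k[x^p,y^p]\subset k[x,y]$ by $\partial_i^p=y_i^p$. Put $\wp(\lambda)=\lambda-\lambda^{1/p}$. By \cite[Sections~1.3, 2.3 and~3.1]{BMR}, the element $\xi^p-\xi^{[p]}$ of $U_\lambda$ is the $p$th power of the element $\xi$ of $S_{\wp(\lambda)}$. Hence $U_\lambda$ is finite over the normal ring $S_{\wp(\lambda)}^p$ of $p$th powers, and this ring is its center.

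Let $q=p^n$. For $u\in\bD$, let $\Nm(u)$ be the determinant of left multiplication by $u$ on $\bD$, viewed as a vector space over its center. Computing in the basis of monomials, and using normality of the center of $U_\lambda$, we get
\begin{equation}\label{norm}
\sigma(\Nm u)=\sigma(u)^q,\qquad \Nm(F_jU_\lambda)\subset F_{qj}S_{\wp(\lambda)}.
\end{equation}
The same formulas hold after extending scalars to $k((\tau))$. The second one reflects the fact that twisted differential operators extend to an order on the compactified twisted cotangent bundle \cite[Section~2.6]{Ne}.

An isomorphism $f:U_\mu\to U_\lambda$ preserves centers. So there is a unique isomorphism of $k$-algebras $\cl(f):S_{\wp(\mu)}\to S_{\wp(\lambda)}$ that agrees with $f$ on $p$th powers. It satisfies
\begin{equation}\label{cl formula}
\cl(f)(\xi_i)^p=f(\xi_i)^p-f(\xi_i^{[p]}),\qquad\text{where }\xi_i^{[p]}\in\{0,\xi_i\}.
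\end{equation}
Since $f$ commutes with norms, we also have
\begin{equation}\label{symbols}
\sigma_f(u)^q=\sigma_{\cl(f)}(\Nm u),\qquad \sigma_f(g^p)=\sigma_{\cl(f)}(g)^p
\end{equation}
for nonzero $u\in\bD$ and $g\in k(x,y)$.

\subsection{The Classical Limit}\label{classical limit}
Fix a nonprincipal ultrafilter on the set of primes; ``almost all $p$'' refers to it. Choose a countable algebraically closed field $k_p$ of each characteristic $p$, and let $\bk$ be their ultraproduct. This field is isomorphic to $\C$. Data of finite type over $\bk$ are defined over a finitely generated subring, which maps to $k_p$ for almost all $p$. Thus such data can be reduced modulo almost all $p$.

The maps $\wp$ give a surjective additive map $\wp:\fh^*(\bk)\to\fh^*(\bk)$. It commutes with $W\rtimes\Out(\fg)$ and vanishes on $\fh^*(\Q)$. If $f$ is a frame of $U_\lambda$ over $\bk$, then \eqref{cl formula} shows that the classical limits of its reductions have the same degree as $f$. The same applies to $f^{-1}$. So we obtain an isomorphism $\cl(f):S_{\wp(\mu)}\to S_{\wp(\lambda)}$ over $\bk$.

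Sometimes each $k_p$ will carry a valuation. We then write $\bo\subset\bk$ for the ultraproduct of the valuation rings. A frame or Poisson frame with parameter in $\fh^*(\bo)$ is {\em integral} if the images of the $\xi_i$ in $A$ or $\bk[x,y]$ have coefficients in $\bo$.

\begin{prop}\label{cl properties}
The map $\cl$ takes frames to Poisson frames. It preserves degrees and composition, and it fixes the frames given by $\Aut(\fg)$. Moreover:
\begin{enumerate}
\item $f$ and $f'$ are parallel if and only if $\cl(f)$ and $\cl(f')$ are.
\item For $\lambda\in\fh^*(\bo)$, a frame $f$ of $U_\lambda$ is integral if and only if $\cl(f)$ is.
\end{enumerate}
\end{prop}
\begin{proof}
For the Poisson property we follow \cite{BKK}. The isomorphism $f$ is defined over a smooth $\Z$-algebra, so its reductions lift to $W_2(k_p)$. They therefore preserve the bracket $p^{-1}[\tilde z,\tilde z']\bmod p$ on the center, where tildes denote lifts. Computed in $A$, this bracket sends $(g^p,h^p)$ to $-\{g,h\}^p$. Hence $\cl(f)$ is Poisson.

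The second sentence is clear from the definition. Part (1) follows from \eqref{symbols}, since the criterion of Lemma \ref{parallel} holds over $\bk$ exactly when it holds modulo almost all $p$. Part (2) follows from \eqref{cl formula}, since the Gauss valuation on $A$ is multiplicative.
\end{proof}

Let $\bK\supset\bk$ be a second such ultraproduct, formed from fields $K_p\supset k_p$. The first half of the next proof is the untwisting argument of \cite[Theorem~2]{BKK}.

\begin{lemma}\label{rationality}
If $f$ is an automorphism of $U_0$ over $\bK$, then the coefficients of $f$ and those of $\cl(f)$ generate the same field over $\bk$.
\end{lemma}
\begin{proof}
Choose a smooth $\bk$-algebra $R$ over which $f$ and $f^{-1}$ are defined, and whose fraction field is generated by the coefficients of $f$. Let $R_p$ be its reductions. Let $b=f(\xi)$ for a root vector $\xi$. Since $\ad b$ is locally nilpotent, each derivation $\delta$ of $R$ satisfies
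\[
\delta(b^p)=(\ad b)^{p-1}(\delta b)=0
\]
modulo almost all $p$. Applying this to generators of the module of derivations, we see that $b^p$ is the $p$th power of an element $g_p\in S_0\otimes R_p$.

Along the boundary of a normal compactification of $\Spec R$, the poles of $g_p$ are bounded by those of $b$. Hence the $g_p$ define an element of $S_0\otimes R$. Root vectors generate $\fg$, so $\cl(f)$ is defined over $R$. By construction it specializes to $\cl(f_s)$ at every $\bk$-point $s$ of $\Spec R$.

By Lemma \ref{parallel} and Proposition \ref{cl properties}(1), $f_s$ is determined by $\cl(f_s)$. In characteristic zero, this implies that the coefficients of $f$ are rational functions of those of $\cl(f)$.
\end{proof}

\section{Degenerations of Twisted Cotangent Bundles}\label{degenerations}
In this section we work over $\C$ and attach a degeneration to a Poisson isomorphism. No noncommutative algebra is involved.

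\subsection{Statement}
Fix a Poisson isomorphism $\phi:S_b\to S_a$. Let $d$ bound the degrees of $\phi$ and $\phi^{-1}$, and put $w=\deg_\phi$. For $t\neq0$, the functions $z_i=t\phi(\xi_i)$ identify $\cN_a$ with $\cN_{tb}$. The varieties $\cN_{tb}$ form a flat family whose fiber at $t=0$ is the nilpotent cone. We denote this fiber, and the divisorial valuation it defines, by $D_0$. For nonzero $g\in S_a$, the function $t^{w(g)}g$ is a polynomial in $t$ and $z$, and it restricts to $\sigma_\phi(g)$ on $D_0$.

Let $\overline{\cN}_a$ be the projective closure of $\cN_a\subset\fg^*$, and let $\pi$ be the Poisson bivector of $\cN_a$. In the coordinates $z$, the bivector $\pi$ is $t$ times the linear Poisson structure.

\begin{thm}\label{model}
After a base change $t=\tau^\nu$, there are a normal variety $\cX$, flat and projective over $\Spec\C[\tau]$, and a line bundle $\cL$ on $\cX$ with the following properties.
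\begin{enumerate}
\item Over $\tau\neq0$, the pair $(\cX,\cL)$ is the constant family $(\overline{\cN}_a,\cO(j))$ for some $j$. Also $h^0(\cX_0,\cL)=\dim F_jS_a$.
\item The special fiber $\cX_0$ is reduced and seminormal.
\item The bivector $\pi$ vanishes to order at least $3$ along every component of $\cX_0$.
\item $D_0$ is a component of $\cX_0$. The functions $1$ and $z_i$ extend to sections of $\cL$, and the section $1$ does not vanish identically on $D_0$.
\end{enumerate}
\end{thm}

\subsection{A Semistable Model}
\subsubsection{The Compactified Twisted Cotangent Bundle}
The $a$-twisted cotangent bundle of the flag variety is a resolution of $\cN_a$. Let $V=V_a$ be its compactification to a $\mathbf P^N$-bundle, and let $H$ be the divisor at infinity. Then $H$ is the pullback of the hyperplane at infinity of $\overline{\cN}_a$, and $H^0(V,jH)=F_jS_a$. Over a translate of the big cell we have $\pi=\sum\partial_{y_i}\wedge\partial_{x_i}$. So $\pi$ is regular on $V$, and the symplectic volume form has divisor $-(N+1)H$. Let $\Omega$ be $t^N$ times this volume form. It is the symplectic volume form of $\cN_{tb}$.

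We write $dd^c=i\partial\bar\partial$, and use the section $1$ to regard weights of metrics on multiples of $H$ as functions. Put $G_0=\log(1+\sum|\xi_i|^2)$ and $\omega_0=dd^cG_0$. We need the following standard consequence of the Ohsawa--Takegoshi theorem and H\"ormander's estimates; see \cite{OT} and \cite[Chapters~13--14]{De}.

\begin{fact}\label{OT}
There are a K\"ahler form $\omega_V\geq\omega_0$ and a constant $C$ with the following property. Suppose $e^{-\Lambda}$ is a singular metric on a line bundle over $V$ with $dd^c\Lambda\geq\omega_V$, and $\Lambda(x)>-\infty$. Then there is a section $g$ with $|g(x)|^2=e^{\Lambda(x)}$ and $\int_V|g|^2e^{-\Lambda}\omega_V^n\leq C$.
\end{fact}

Since $H$ is big, Kodaira's lemma gives an integer $m_0$ and a function $\beta\leq0$ with
\[
m_0\omega_0+dd^c\beta\geq3\omega_V .
\]
Here $e^\beta$ is the squared norm of a nonzero holomorphic section for a smooth metric. For any $c>0$, the function $\log(e^\beta+c)$ is smooth and $m_0\omega_0$-plurisubharmonic.

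\subsubsection{The Weight $G$}
For $j\geq d$, choose a basis $g_1,g_2,\dots$ of $F_jS_a$ that contains $1$ and the $\phi(\xi_i)$, and for which the symbols $\sigma_\phi(g_i)$ are linearly independent. The functions $t^{w(g_i)}g_i$ form a $\C[t]$-basis for the elements of $F_jS_a[t^{\pm1}]$ that are regular along $D_0$. Let $\Sigma_j$ be the sum of their squared absolute values.

Let $m\geq2m_0$ be a large multiple of $d$, and put
\[
G=\frac{\log\Sigma_m+\log\Sigma_d}{m+d},\qquad m'=m-m_0,\qquad\epsilon=m^{-1/2},\qquad T=\log\frac1{|t|}.
\]
The order of choices matters below. {\em Constants denoted $C,C_0,C_1$ are independent of $m$.} Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on everything except $t$. We let $t\to0$ last.

Put $\omega_z=dd^c|z|^2$. We have $0\leq w(g_i)\leq dj$, and $\Sigma_d^{m/d}\lesssim\Sigma_m$ by the basis property. Also $dd^c\log\Sigma_d\geq\Sigma_d^{-2}\omega_z$. It follows that
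\begin{equation}\label{G bounds}
\begin{gathered}
G\geq0,\qquad |G-G_0|\leq CT,\qquad \log\Sigma_m\leq mG+CT,\\
1+|z|^2\leq\Sigma_d\lesssim e^{dG},\qquad dd^cG\gtrsim e^{-2dG}\omega_z.
\end{gathered}
\end{equation}

\subsubsection{The Model}
Apply semistable reduction \cite{KKMS}, after a base change $t=\tau^\nu$ with $\nu>\max(6,2/\epsilon)$. We get a smooth variety $\cY$ and a projective birational morphism $\cY\to V\times\Spec\C[\tau]$ that is an isomorphism over $\tau\neq0$, such that $\cY_0$ is a reduced divisor with simple normal crossings. We may assume that $D_0$ is a component of $\cY_0$. We may also assume that, for $j=d,m$, the sections $t^{w(g_i)}g_i$ of $jH$ generate a line bundle $M_j$ on $\cY$. Put
\[
M=\frac{M_m+M_d}{m+d},\qquad r=2dn.
\]
Then $G$ is the weight of a smooth metric on $M$.

A smooth metric on the relative canonical bundle of $\cY$ gives a volume form $dv$ on each smooth fiber. Let $l$ be a multiple of $m+d$. A section of $l(K_\cY+rM)$ can be written as $s\,\Omega^l$ with $s\in F_{l(r-N-1)}S_a[\tau^{\pm1}]$. Put
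\[
\mu_s=|s|^{2/l}e^{-rG}|\Omega|^2.
\]
The ratio $\mu_s/dv$ extends continuously to $\cY$, and it vanishes exactly where the section does.

Let $\eta$ be a Fubini--Study form on $\cY$. Writing $\tau$ locally as a product of coordinates, we find that on the fibers
\begin{equation}\label{eta}
|\tau|^2dv\lesssim\eta^n\lesssim dv.
\end{equation}
On the fiber over $\tau\neq0$ we can write $\eta=\eta_0+dd^c\psi$, where $\eta_0$ is a fixed K\"ahler form on $V$ and $|\psi|=O(T)$. Choose $\delta>0$, independent of $t$, such that $m'\delta|\psi|\leq T$ and $m'\delta\eta_0\leq\omega_V$.

\subsection{Vanishing of the Poisson Bivector}
\begin{prop}\label{vanishing}
Let $m$ be sufficiently large. If some section $s\,\Omega^l$ of $l(K_\cY+rM)$ does not vanish identically on a component $D$ of $\cY_0$, then $\pi$ vanishes along $D$ to order at least $\nu/2$.
\end{prop}
\begin{proof}
{\em Step 1. A Monge--Amp\`ere equation.}
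We have $\omega_z^n=|J|^2|\Omega|^2$, where $J$ is a vector of polynomials of degree $N$ in $z$. Its entries are sections of $(r-N-1)H$ that vanish on $H$. On the fiber over $\tau\neq0$, define
\begin{align*}
h&=\left(|J|^{2l}+|t|^{2l\epsilon}|s|^2+e^{-T^2}e^{l(r-N-1)G_0}\right)^{1/l},\\
\mu&=(e^\beta+e^{-T^2})^{1/m'}\,h\,e^{-rG}|\Omega|^2,\\
\theta&=dd^cG+m^{-1}\omega_0+\delta\eta.
\end{align*}
Then $\mu$ is a smooth positive volume form on $V$, and $\theta$ is a K\"ahler form. Since $\log h$ is plurisubharmonic, $\Ric\mu\leq(r+2m_0)\theta$. By \cite{Au,Y}, there is a K\"ahler form $\omega=\theta+dd^cu$ with
\[
\omega^n=e^u\mu.
\]
Put $r'=r+2m_0+2$, a number independent of $m$. Then $\Ric\omega\leq(r'-1)\theta$.

\smallskip\noindent
{\em Step 2. An upper bound for $u$.} We claim that
\begin{equation}\label{upper}
m'u+\beta\leq C_0T\quad\text{on }V.
\end{equation}
Consider the weight
\[
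\Lambda=m'(G+u+\delta\psi)+m_0G_0+\beta
\]
on $mH$. Its curvature is at least $-\omega_0-m'\delta\eta_0+3\omega_V\geq\omega_V$. By \eqref{G bounds},
\begin{equation}\label{Lambda}
|\Lambda-(m'u+\beta+mG)|\leq CT.
\end{equation}

Choose coordinates $(t,\zeta)$ on the family $\{\cN_{tb}\}$ near a smooth point of $D_0$, and small polydiscs $B'\Subset B$ in the variables $\zeta$. For $t\neq0$ we regard these polydiscs as subsets of $V$. On $B$ we have
\[
G=O(1),\qquad \mu\gtrsim e^{\beta/m'}|d\zeta|^2,\qquad \omega_V^n\geq e^{-CT}|d\zeta|^2.
\]
Since $\int e^u\mu=\int\theta^n=O(1)$, we get $\int_Be^{\Lambda/m'}|d\zeta|^2\lesssim e^{CT/m'}$. The mean value inequality then gives $\Lambda\leq CT$ on $B'$.

Now take $x\notin H$ with $\beta(x)>-\infty$, and let $g\in F_mS_a$ be given by Fact \ref{OT}. Then $\int_{B'}|g|^2|d\zeta|^2\leq e^{CT}$. On $B'$, the functions $t^{w(g_i)}g_i$ have linearly independent limits as $t\to0$. So the coefficients of $g$ in this basis are at most $e^{CT}$, and
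\[
e^{\Lambda(x)}=|g(x)|^2\leq e^{CT}\Sigma_m(x).
\]
Together with \eqref{G bounds} and \eqref{Lambda}, this proves \eqref{upper}.

In particular, $u\leq O(T)$ on a fixed open subset of $V$. The function $u+G-G_0+\delta\psi$ is plurisubharmonic with respect to a fixed form, so $u\leq O(T)$ on all of $V$. For large $m$, we conclude from \eqref{upper} that
\begin{equation}\label{density}
\omega^n\leq|t|^{-\epsilon}\,h\,e^{-rG}|\Omega|^2.
\end{equation}

\smallskip\noindent
{\em Step 3. The maximum principle.}
Let $\Psi=\log|\pi|_\omega^2-r'u$. Since $\pi$ is holomorphic, the Bochner inequality and the upper bound on $\Ric\omega$ give
\[
\Delta_\omega\log|\pi|^2_\omega\geq-(r'-1)\tr_\omega\theta
\]
wherever $\pi\neq0$. As $\Delta_\omega u=n-\tr_\omega\theta$, we get $\Delta_\omega\Psi\geq\tr_\omega\theta-r'n$. Hence $\theta\leq r'n\,\omega$ at a point $x_0$ where $\Psi$ is maximal.

We claim that at $x_0$ the first term in $h$ is the largest. Otherwise we would have $he^{-rG}|\Omega|^2\lesssim|t|^{2\epsilon}dv$ there, and \eqref{eta} and \eqref{density} would give
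\[
|\tau|^2dv\lesssim\theta^n\lesssim\omega^n\lesssim|t|^\epsilon dv.
\]
This is impossible for small $t$, because $\nu\epsilon>2$.

It follows that $x_0\notin H$, that $\omega_z$ is nondegenerate at $x_0$, and that at this point
\[
\omega\gtrsim e^{-2dG}\omega_z,\qquad \omega^n\lesssim\min(e^u,|t|^{-\epsilon})\,e^{-2dnG}\omega_z^n.
\]
These inequalities show that $u(x_0)\geq-O(1)$. They also show that the product of any two of the $n$ eigenvalues of $\omega$ with respect to $\omega_z$ is $\lesssim|t|^{-\epsilon}e^{-4dG}$. On the other hand, $|\pi|^2_{\omega_z}\lesssim|t|^2|z|^2\lesssim|t|^2e^{dG}$. Therefore
\begin{equation}\label{Psi}
\Psi\leq\Psi(x_0)\leq-(2-\epsilon)T+O(1)\quad\text{on }V.
\end{equation}

\smallskip\noindent
{\em Step 4. Evaluation near $D$.}
Choose coordinates $(\tau,\zeta)$ on $\cY$ at a general point of $D$, and a small polydisc $B''$ in $\zeta$. On $B''$ we have $\mu_s\asymp|d\zeta|^2$. The Euclidean norm of $\pi$ there satisfies $|\pi|_\zeta\asymp|\tau|^{o}$, where $o$ is the order of $\pi$ along $D$.

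By \eqref{eta}, the total mass of $\mu_s$ is at most $e^T$. Using \eqref{G bounds} and the mean value inequality for $|s|^{2/l}$ on $V$, we get $\mu_s\leq e^{CT}\omega_V^n$. A small negative power of $e^\beta$ is integrable on $V$. So there is a constant $C_1$ such that the $\mu_s$-measure of $\{\beta<-C_1T\}$ tends to zero. In addition, $\int_V\omega\wedge\eta^{n-1}=O(1)$.

We can therefore choose a point of $B''$ at which $\beta\geq-C_1T$ and the eigenvalues of $\omega$ in the coordinates $\zeta$ are $O(1)$. For large $m$, at this point we have $u\leq\epsilon T$ by \eqref{upper}, and
\[
\omega^n\gtrsim e^u|t|^{3\epsilon}|d\zeta|^2.
\]
Since the eigenvalues are bounded above, $|\pi|_\omega^2\gtrsim e^u|t|^{3\epsilon}|\pi|_\zeta^2$. Now \eqref{Psi} gives
\[
\log|\pi|_\zeta^2\leq\Psi+(r'-1)u+3\epsilon T+O(1)\leq-\big(2-(r'+3)\epsilon\big)T+O(1).
\]
If $(r'+3)\epsilon<1$, this implies $o\geq\nu/2$.
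\end{proof}

\subsection{The Canonical Model}
\begin{proof}[Proof of Theorem \ref{model}]
Fix $m$ as in Proposition \ref{vanishing}. Since $M$ is semiample, there is an effective $\Delta\sim_\Q rM$ such that $(\cY,\Delta)$ is klt and $(\cY,\Delta+\cY_0)$ is log canonical. The divisor $K_\cY+\Delta$ is big on the general fiber. By \cite[Theorem~1.2]{BCHM}, it has a log canonical model $\cX$ over $\Spec\C[\tau]$. Let $\cL$ correspond to $l(K_\cY+rM)$, with $l$ large and divisible. Part (1) holds with $j=l(r-N-1)$, by Serre vanishing.

The map $\cY\dashrightarrow\cX$ extracts no divisors, so $\cX_0$ is reduced. Since $\cY_0$ is principal, the image of the pair $(\cY,\Delta+\cY_0)$ on $\cX$ is again log canonical. A union of log canonical centers is seminormal \cite[Theorem~9.1]{Fu}, which gives (2). Each component of $\cX_0$ comes from a component of $\cY_0$ on which some section of $l(K_\cY+rM)$ is not identically zero. So Proposition \ref{vanishing} gives (3).

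For (4), let $v$ be the valuation of a component of $\cY_0$, and put $v(z)=\min(0,\min_iv(z_i))$. The varieties $V_{tb}$ form a smooth projective family birational to $\cY$. Computing on this family, we see that $\Omega\wedge d\tau$ has order at least $(N+1)v(z)$ at $v$. By \eqref{G bounds}, the sections $\Omega^l$ and $z_i\Omega^l$ of $l(K_\cY+rM)$ then have order at least
\[
\big(1+l(N+1)-lr/d\big)\,v(z)\geq0.
\]
So they are regular, and $\Omega^l$ has order zero along $D_0$. Their ratios $z_i$ generate the function field of $D_0$, so $D_0$ is not contracted.
\end{proof}

\section{Lifting Poisson Frames}\label{lifting}
In this section we reduce the degeneration modulo $p$ and use it to invert the classical limit. Let $\bk\cong\C$ be as in Section \ref{classical limit}. Fix $\lambda\in\fh^*(\bk)$ and a Poisson frame $\phi$ of $S_a$, where $a=\wp(\lambda)$. Let $(\cX,\cL)$ be given by Theorem \ref{model}. We use the same letters for the reductions over $k=k_p$. Put $K=k((\tau))$ and $\bD_K=\Frac(A\otimes K)$.

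\subsection{Symbols Along a Component}
Let $D$ be a component of $\cX_0$, with valuation $v_D$. Let $c+2$ be the order of $\pi$ along $D$, so that $c\geq1$. The restriction of $\tau^{-c-2}\pi$ is a bracket $\{\,,\}_D$ on the function field of $D$. We denote residues by bars.

\begin{prop}\label{local}
For almost all $p$, the formula $\hat v_D(u)=v_D(\Nm u)/q$ defines a $\Z$-valued valuation on $\bD_K$. Its residue ring embeds in $k(D)$ in such a way that, whenever $\hat v_D(u),\hat v_D(u')\geq0$,
\[
\bar u^{\,q}=\overline{\Nm u},\qquad \overline{\tau^{-c-2}[u,u']}=\{\bar u,\bar u'\}_D.
\]
In particular, the second residue is defined.
\end{prop}
\begin{proof}
{\em Step 1. Darboux coordinates.} We begin in characteristic zero. Let $\kappa$ be the function field of $D$, and choose \'etale coordinates $(\tau,\zeta)$ on $\cX$ near the generic point of $D$. Over the local ring of $D$, the matrix of $\pi$ has elementary divisors $\tau^{c_1+2},\dots,\tau^{c_N+2}$, each occurring twice, with $c=c_1\leq c_2\leq\cdots$.

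Extend scalars to $\kappa$ and complete at the tautological $\kappa$-point of $D$. The Poisson structure $\tau^{-c-2}\pi$ has an invertible entry. So the formal Darboux--Weinstein argument, which works over the $\Q$-algebra $\kappa[[\tau]]$, splits off a conjugate pair of coordinates. The remaining factor has the remaining elementary divisors, and we repeat the argument. This gives centered coordinates whose only nonzero brackets are $\{Y_i',X_i'\}=\tau^{c_i+2}$.

Substituting $X_i'=\tau X_i$ and $Y_i'=\tau Y_i$, we obtain a homomorphism
\[
\iota:\cO_{\cX,D}\to\kappa[X,Y][[\tau]],\qquad\iota(g)=\bar g+\tau g_1.
\]
It is Poisson for the brackets $\{Y_i,X_i\}=\tau^{c_i}$. Let $\{\,,\}_i$ be the standard bracket in the variables $X_i,Y_i$. Using the Poincar\'e lemma for the first formula below, we find $\Theta\in\kappa[X,Y,\tau^{-1}]$ such that
\begin{align}
\iota^*\Big(\sum y_i\,dx_i\Big)&\equiv\sum\tau^{-c_i}Y_i\,dX_i+d\Theta \pmod\tau,\label{one form}\\
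\sum_{c_i=c}\{g_1,g_1'\}_i&\equiv\{\bar g,\bar g'\}_D\pmod\tau.\label{bracket}
\end{align}

By \'etaleness, $\iota$ is determined by the series $\iota(\zeta_i)$. We replace these series by truncations of high order. This preserves \eqref{one form}. It also preserves \eqref{bracket}, which need only be checked on the $\zeta_i$. The data are now of finite type, so we obtain a map $\iota$ with the same two properties for almost all $p$. From now on $\kappa=k(D)$.

\smallskip\noindent
{\em Step 2. The Brauer class.}
Put $E_1=\kappa(X,Y)((\tau))$ and $E_0=\kappa(X^p,Y^p)((\tau))$. The map $\iota$ embeds $K(x,y)$ in $E_1$, and it embeds the center $K(x^p,y^p)$ of $\bD_K$ in $E_0$.

For $g,h\in E_0$, let $(g,h)$ be the central simple algebra generated by elements $\mathsf g,\mathsf h$ with $\mathsf g^p=g$, $\mathsf h^p=h$ and $[\mathsf g,\mathsf h]=1$. The rule $g\,dh\mapsto(g,h)$ defines a homomorphism from $\Omega^1_{E_0}$ to the Brauer group that vanishes on exact forms \cite[Section~9.2]{GS}. Composing with the $p$th power map $E_1\to E_0$, we get a homomorphism on $\Omega^1_{E_1/E_0}$ given by $g\,dh\mapsto(g^p,h^p)$.

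This homomorphism kills $g\,dX_i$ when $g$ has positive valuation. Indeed, $(g^p,X_i^p)$ is split by a root of $Z^p-Z=(gX_i)^p$, and Hensel's lemma provides such a root in $E_0$. The same holds for $g\,dY_i$. Comparing classes by \eqref{one form}, and then dimensions, we find that
\[
\bD_K\otimes E_0\cong\bigotimes_i(\tau^{-pc_i}Y_i^p,X_i^p).
\]

The right side has generators $\hat X_i,\hat Y_i$ with $\hat X_i^p=X_i^p$, $\hat Y_i^p=Y_i^p$ and $[\hat Y_i,\hat X_i]=\tau^{c_i}$. They generate an order $\cW$ over $\kappa(X^p,Y^p)[[\tau]]$, and $\cW/\tau\cW$ is the field $\kappa(X,Y)$. So the $\tau$-adic filtration defines a $\Z$-valued valuation. For $u\in\cW$, the norm of $u$ reduces to the field norm of $\bar u$, which is $\bar u^{\,q}$. Hence this valuation restricts to $\hat v_D$ on $\bD_K$. If $u\in\cW\cap\bD_K$, then $\bar u^{\,q}\in\kappa$. Since $\kappa$ is algebraically closed in $\kappa(X,Y)$, we get $\bar u\in\kappa$.

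\smallskip\noindent
{\em Step 3. Commutators.}
Let $u\in\cW\cap\bD_K$, and write $u=\bar u+\tau u_1$ with $u_1\in\cW$. The element $\bar u\in\kappa$ is central in $\cW$. Choose $g\in\cO_{\cX,D}$ with $\bar g=\bar u$. Then
\[
\tau^{-p}(u^p-g^p)=u_1^p-g_1^p
\]
lies in $\cW\cap\bD_K$. Its residue $(\bar u_1-\bar g_1)^p$ therefore lies in $\kappa$, and so $\bar u_1-\bar g_1\in\kappa$.

Do the same for $u'$. Then $[u,u']=\tau^2[u_1,u_1']$, and $\tau^{-c}[u_1,u_1']$ has residue $\sum_{c_i=c}\{\bar u_1,\bar u_1'\}_i$. By \eqref{bracket}, this is $\{\bar u,\bar u'\}_D$.
\end{proof}

\subsection{The Lifting Theorem}
\begin{thm}\label{lifting thm}
For every $\lambda\in\fh^*(\bk)$, the map $\cl$ is a bijection from the frames of $U_\lambda$ to the Poisson frames of $S_{\wp(\lambda)}$.
\end{thm}
\begin{proof}
Injectivity follows from Lemma \ref{parallel} and Proposition \ref{cl properties}(1). It remains to lift $\phi$.

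\smallskip\noindent
{\em Step 1. Counting symbols.}
Let $\cX_0'$ be the normalization of $\cX_0$. In characteristic zero, seminormality is the same as weak normality. By \cite{Ma}, a local function on $\cX_0'$ therefore descends to $\cX_0$ exactly when its two pullbacks to $(\cX_0'\times_{\cX_0}\cX_0')_{\rm red}$ agree. This is the exactness of a sequence of coherent sheaves, so it persists for almost all $p$. So do the normality of $\cX_0'$ and the reducedness of the other two schemes. Thus, modulo $p$, a rational section of $\cL|_{\cX_0}$ is regular as soon as its $q$th power is.

Work modulo such a prime. Let $n_D$ be the order of the section $1$ of $\cL$ along a component $D$, and put
\[
\cE=\{u\in F_jU_\lambda\otimes K:\ \hat v_D(u)\geq-n_D\text{ for every }D\}.
\]
This is the unit ball of a norm over the complete field $K$, so it is a lattice. For $u\in\cE$, the residues of the elements $\tau^{n_D}u$ define a rational section of $\cL|_{\cX_0}$. This section vanishes exactly when $u\in\tau\cE$.

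By \eqref{norm} and Proposition \ref{local}, $\Nm u$ is a regular section of $\cL^q$ over $k[[\tau]]$, and it restricts to the $q$th power of our rational section. So the latter is regular, and we have an injection
\[
\cE/\tau\cE\hookrightarrow H^0(\cX_0,\cL).
\]
Both sides have dimension $\dim F_jU_\lambda=\dim F_jS_a$. The injection is therefore bijective. By Theorem \ref{model}(4), each coordinate $z_i$ on $D_0$ is the residue of an element of $F_jU_\lambda\otimes K$.

\smallskip\noindent
{\em Step 2. The frame.}
For nonzero $u\in U_\lambda$, put $\hat w(u)=-\hat v_{D_0}(u)/\nu$, and let $\hat\sigma(u)$ be the residue of $\tau^{\nu\hat w(u)}u$ on $D_0=\cN_0$. Then $\hat\sigma(u)^q=\sigma_\phi(\Nm u)$. Since $S_0$ is normal, $\hat\sigma(u)$ is a homogeneous element of $S_0$ of degree $\hat w(u)$. So $\gr_{\hat w}U_\lambda$ is a graded subalgebra of $S_0$.

Choose a basis of $F_jU_\lambda$ with linearly independent symbols $\hat\sigma$. Every residue on $D_0$ of an element of $F_jU_\lambda\otimes K$ is a linear combination of these symbols. Step 1 now shows that $\gr_{\hat w}U_\lambda=S_0$, and that $\{u:\hat w(u)\leq1\}\subset F_jU_\lambda$.

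The bivector $\pi$ has order $\nu$ along $D_0$, and $\{\,,\}_{D_0}$ is the bracket of $S_0$. By Proposition \ref{local}, the space $\{u:\hat w(u)\leq1\}$ is therefore a central extension of the Lie algebra $\fg$ by $k$. For large $p$ this extension splits. We obtain a Lie homomorphism $f:\fg\to F_jU_\lambda$ with $\hat\sigma(f(\xi))=\xi$.

The induced map $U(\fg)\to U_\lambda$ is surjective. It sends the basic generators of $k[\fc]$ to central elements with $\hat w<p$, and such elements are scalars. So $f$ factors through some $U_\mu$. The map $U_\mu\to U_\lambda$ is an isomorphism, since it is one on associated graded algebras, and $\sigma_f=\hat\sigma$. From $\xi_i^p-\xi_i^{[p]}\in S_a^p$ we get $\hat w(\xi_i)=w(\xi_i)\leq d$, so $f^{-1}$ has degree at most $d$.

The bounds $j$ and $d$ do not depend on $p$. We therefore obtain a frame $f$ over $\bk$. By \eqref{symbols}, $\cl(f)$ is parallel to $\phi$, and so $\cl(f)=\phi$ by Lemma \ref{parallel}.
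\end{proof}

\section{Horizontal Automorphisms and the Main Theorems}\label{main section}
In this section we vary the parameter, and we assemble frames into automorphisms of $U(\fg)$ and $S(\fg)$.

\subsection{The Action on the Center}
For the enveloping algebra, the next lemma is close to results of \cite{AP}. We include a proof.

\begin{lemma}\label{center}
Every automorphism of $U(\fg)$, and every Poisson automorphism of $S(\fg)$, acts on $\fc$ by an element of $\Out(\fg)$.
\end{lemma}
\begin{proof}
An automorphism of $U(\fg)$ permutes the finite-dimensional simple modules and preserves their dimensions. By Weyl's dimension formula, its action on $\fc$ preserves the square of the product of the positive coroots. The map $\fh^*\to\fc$ is ramified exactly over the zeros of this function, with index $2$. By Abhyankar's lemma, purity, and simple connectedness of $\fh^*$, the action lifts to a polynomial automorphism of $\fh^*$.

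The lift permutes the coroots up to scalars, so it is linear. It permutes the regular integral weights, so it preserves the weight lattice. Coroots are primitive in the dual lattice, so the lift is an automorphism of the root system.

A Poisson automorphism of $S(\fg)$ preserves the ideal generated by all brackets, which is the ideal of the origin. Its linear part lies in $\Aut(\fg)$, and we may assume that it is the identity. The first nonlinear term is then a cocycle $\fg\to S^i(\fg)$, hence a Hamiltonian vector field by Whitehead's lemma. By induction, the automorphism agrees to any finite order with a product of formal Hamiltonian flows. These flows fix the Poisson center.
\end{proof}

\subsection{Parallel Transport}
We work over an ultraproduct $\bk$ as in Section \ref{classical limit}.

\begin{prop}\label{transport}
Let $f$ be a frame of $U_\lambda$. For every $\mu\in\fh^*(\bk)$ there is a unique frame $f_\mu$ of $U_\mu$ parallel to $f$, and $f_\mu$ depends polynomially on $\mu$. If $\lambda,\mu\in\fh^*(\bo)$ and $f$ is integral, then $f_\mu$ is integral. The same statements hold for Poisson frames.
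\end{prop}
\begin{proof}
Uniqueness is Lemma \ref{parallel}. Let $d$ bound the degrees of $f$ and $f^{-1}$. Let $Z$ be the set of $\mu$ for which $U_\mu$ has a frame parallel to $f$ that, together with its inverse, has degree at most $d$. All the spaces $F_dU_\mu$ lie in one finite-dimensional subspace $A'\subset A$, and on $A'$ the criterion of Lemma \ref{parallel} is a system of linear equations. Hence $Z$ is constructible.

Let $\mu\in Z$ and $\chi\in\fh^*(\Q)$. Since $\wp(\mu+\chi)=\wp(\mu)$, Theorem \ref{lifting thm} gives a frame of $U_{\mu+\chi}$ with classical limit $\cl(f_\mu)$. By Proposition \ref{cl properties}, this frame is parallel to $f$ and satisfies the same degree bounds. So $Z$ is stable under $\fh^*(\Q)$, and
\begin{equation}\label{translation}
\cl(f_{\mu+\chi})=\cl(f_\mu).
\end{equation}
As $Z$ contains $\lambda$, it is dense, so it contains a nonempty open set. Every coset of $\fh^*(\Q)$ meets this open set. Thus $Z=\fh^*$.

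The spaces $\{u\in F_dU_\mu:\deg_f(u)\leq1\}$ are the fiberwise kernels of a map of vector bundles on $\fh^*$. They equal $\bk\oplus f_\mu(\fg)$, so they have constant dimension and form a subbundle. Choose polynomial sections $u_\xi$ of this subbundle with $\sigma_f(u_\xi)=\xi$. Then $f_\mu([\xi,\xi'])=[u_\xi,u_{\xi'}]$, so $f_\mu$ is polynomial in $\mu$.

Suppose $f$ is integral. By \eqref{translation} and Proposition \ref{cl properties}(2), so is $f_{\lambda+\chi}$ for every $\chi\in\fh^*(\Q)$. Since $\Q\subset\bo$, interpolation shows that $f_\mu$ has integral coefficients as a polynomial in $\mu-\lambda$.

For Poisson frames, existence, boundedness of degree and integrality follow by applying $\cl$. Here we use Theorem \ref{lifting thm} and the surjectivity of $\wp$ on $\fh^*(\bk)$ and on $\fh^*(\bo)$. Polynomial dependence is then proved as above.
\end{proof}

\begin{defn}
An endomorphism of $U(\fg)$ is {\em horizontal} if its reductions $\fg\to U_\mu$, for all $\mu\in\fh^*$, are mutually parallel frames. We define horizontal Poisson endomorphisms of $S(\fg)$ in the same way.
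\end{defn}
This definition makes no reference to characteristic $p$.

\begin{proof}[Proof of Theorem \ref{thm 2}]
Let $(f_\mu)$ be a parallel family of frames, and put $\phi=\cl(f_0)$. The variety $\cN_b$ has a zero-dimensional symplectic leaf only when $b=0$, so $\phi\in\Gamma$. Whenever $\wp(\mu)=0$, Lemma \ref{parallel} gives $\cl(f_\mu)=\phi$.

Since $\cl$ is injective, $f_\mu$ depends only on $W\mu$ when $\mu$ is rational. By density this holds for all $\mu$. The family is therefore a Lie homomorphism
\[
\fg\to\big(U(\fg)\otimes_{\bk[\fc]}\bk[\fh^*]\big)^W=U(\fg).
\]
So every frame is a reduction of exactly one horizontal endomorphism. By Theorem \ref{lifting thm}, horizontal endomorphisms correspond bijectively to elements $\phi\in\Gamma$. We denote them by $Q(\phi)$. By density, $Q(\gamma)=\gamma$ for $\gamma\in\Aut(\fg)$.

For rational $\mu$, the endomorphism $Q(\phi)$ induces an isomorphism $U_{\mu'}\to U_\mu$ with $\wp(\mu')=0$. Hence the reduction of $Q(\phi)Q(\phi')$ at $\mu$ is a frame with classical limit $\phi\phi'$. By density, $Q(\phi)Q(\phi')=Q(\phi\phi')$. Thus $Q$ is a homomorphism to $\Aut U(\fg)$, and (1) holds.

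The classical limits of the reductions of $Q(\phi)$ form the parallel family of Poisson frames through $\phi$. This family is polynomial by Proposition \ref{transport}. It is $W$-invariant because $\wp$ is surjective and $W$-equivariant. So it defines a horizontal Poisson endomorphism $P(\phi)$, whose reductions satisfy
\[
P(\phi)_{\wp(\mu)}=\cl\big(Q(\phi)_\mu\big).
\]
Since $\cl$ preserves composition, $P$ is a homomorphism. Theorem \ref{lifting thm} now gives (2). Part (3) follows from Lemma \ref{center}, because $\wp$ commutes with $\Out(\fg)$.
\end{proof}

\subsection{The Isomorphism of Automorphism Groups}
\begin{proof}[Proof of Theorem \ref{thm 1}]
Identify $\C$ with the ultraproduct $\bk$ of the fields $k_p=\overline{\mathbb F}_p$. Let $K_p$ be an algebraic closure of $k_p(\fc)$, and let $\bK$ be the ultraproduct of the $K_p$. Then $\bK$ contains $\bk(\fc)$, and all the preceding results apply over $\bK$.

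Put $R=\bk[\fc]$, and let $\lambda\in\fh^*(\bK)$ lie over the tautological point of $\fc$. Then $U_\lambda=U(\fg)\otimes_R\bK$ and $S_\lambda=S(\fg)\otimes_R\bK$. No nontrivial diagram automorphism fixes the tautological point. So Theorem \ref{thm 2} over $\bK$ gives isomorphisms
\begin{equation}\label{generic}
\Aut U_\lambda\xleftarrow{\ \sim\ }\Gamma^\circ(\bK)\xrightarrow{\ \sim\ }\PAut S_\lambda,
\end{equation}
sending $\phi$ to $Q(\phi)_\lambda$ and to $P(\phi)_\lambda$. We claim that if one of $Q(\phi)_\lambda$, $\phi$, $P(\phi)_\lambda$ has coefficients in $R$, then all three do.

We first prove this with $\bk(\fc)$ in place of $R$. Field automorphisms of $\bK$ preserve horizontality, and a horizontal automorphism is determined by any one of its reductions. Hence $Q(\phi)_\lambda$ is fixed by $\Aut(\bK/\bk(\fc))$ exactly when $Q(\phi)_0$ is. The same holds for $P(\phi)_\lambda$ and $P(\phi)_0=\phi$. By Lemma \ref{rationality}, $Q(\phi)_0$ and $\phi$ have the same field of definition over $\bk$.

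Next let $g\in R$ be irreducible. For almost all $p$, extend the valuation defined by the reduction of $g$ to $K_p$. The resulting ring $\bo\subset\bK$ satisfies $\bo\cap\bk(\fc)=R_{(g)}$, and $\lambda\in\fh^*(\bo)$. By Fact \ref{basic facts} over the residue field of $\bo$, a frame defined over $\bk(\fc)$ is integral exactly when its coefficients have no pole along $g=0$. By Propositions \ref{transport} and \ref{cl properties}(2), integrality is equivalent for
\[
Q(\phi)_\lambda,\qquad Q(\phi)_0,\qquad\phi,\qquad P(\phi)_\lambda.
\]
Since $R$ is a polynomial ring, the claim follows.

Applying the claim to $\phi$ and $\phi^{-1}$, we see that \eqref{generic} restricts to isomorphisms of groups of $R$-linear automorphisms
\begin{equation}\label{linear}
\Aut_RU(\fg)\cong\Gamma^\circ(R)\cong\PAut_RS(\fg).
\end{equation}
They are the identity on the adjoint group.

Let $\gamma\in\Out(\fg)$. Its action on $\fc$ extends to the fields $K_p$, and hence to an automorphism of $\bK$ that commutes with $Q$ and $P$. Also $Q(\gamma)=P(\gamma)=\gamma$. So conjugation by $\gamma$ on either end of \eqref{linear} corresponds to conjugation by the automorphism $\gamma\otimes\gamma$ of $S_0\otimes R$. Finally, Lemma \ref{center} gives
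\[
\Aut U(\fg)=\Aut_RU(\fg)\rtimes\Out(\fg),\qquad\PAut S(\fg)=\PAut_RS(\fg)\rtimes\Out(\fg).
\]
Both groups are therefore isomorphic to \eqref{structure}, compatibly with $\Aut(\fg)$ and with the actions on $\fc$.
\end{proof}

\begin{remark}
Let $\xi$ be a root vector, $g\in\C[\fc]$ and $i\geq1$. Our isomorphism takes $\exp\ad(g\xi^i)$ to the time-one Hamiltonian flow of $g\xi^i$. To see this, we may assume that $\xi$ acts on the big cell as $\partial_1$. Over $\bK$, the automorphism of each $U_\mu$ is then induced by the substitution $x_1\mapsto x_1+ig\,\partial_1^{i-1}$, which does not depend on $\mu$. It is therefore horizontal, and its classical limit is $x_1\mapsto x_1+ig\,y_1^{i-1}$. For $\mathfrak{sl}_2$, with $i=1$ and $g$ the Casimir element, the classical side is Nagata's automorphism.
\end{remark}

\end{document}
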